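\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\numberwithin{equation}{section}

\newfont{\cyrr}{wncyr10}
\def\Sh{\mbox{\cyrr Sh}}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\PP{\mathbf{P}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\bmu{\boldsymbol{\mu}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
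\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\title[Odd torsion in Shafarevich-Tate groups]{Odd torsion in Shafarevich-Tate groups of quadratic twists of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$, and $n$ an odd integer.
We prove that infinitely many quadratic twists of $A$ have an element of order $n$
in their Shafarevich-Tate group in two cases: for every $n$, if $A[n]$ and the
$n$-th roots of unity are rational over $K$; and for $n = 3$ or $5$, if $A[n]$ has a
two-dimensional direct summand with cyclotomic determinant.  The second case includes all
elliptic curves over all number fields, and many abelian varieties with real multiplication.
The proof uses no information about Mordell-Weil ranks.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a nonzero abelian variety over a number field $K$, and let $n \ge 2$.
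Bhargava, Klagsbrun, Lemke Oliver and Shnidman conjecture \cite[Conjecture 1.1]{bklos}
that the Shafarevich-Tate group $\Sh(A^\chi/K)$ has an element of order $n$ for a positive
proportion of the quadratic twists $A^\chi$ of $A$.  A good deal is known when $n$ is a power of $2$
(see \cite{smith,kimyu}).  For odd $n$ the evidence includes
\begin{itemize}
\item
infinitely many such twists for elliptic curves over $\Q$ with a rational point of order
$n = 3$, $5$ or $7$, under mild hypotheses \cite{balogono},
\item
a positive proportion for certain abelian varieties, mostly elliptic curves, with two
independent isogenies \cite{bklos},
\item
twists with an element of prime order $p$ for certain modular abelian varieties over $\Q$
with an isogeny of degree $p$ \cite{shnidmanweiss},
\item
infinitely many twists with an element of order $3$ for one isogeny class of elliptic curves
over $\Q$ with no $3$-isogeny, assuming Bunyakovsky's conjecture \cite{shiga}.
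\end{itemize}
In each of these one makes a Selmer group large, and then bounds the Mordell-Weil rank by
a second descent or by the nonvanishing of an $L$-value.  For a general $A/K$ and a sparse set
of twists, neither kind of bound is available.  So even the following weak form of the
conjecture has been answered only for special $A$.

\begin{ques}
\label{q}
Are there infinitely many quadratic characters $\chi$ of $K$ such that $\Sh(A^\chi/K)$ has an
element of order $n$?
\end{ques}

Theorem \ref{main} below gives a positive answer under a hypothesis on the Galois module $A[n]$
alone.  For example, it shows that in each line of the following table, the group on the
right is a direct summand of $\Sh(A^\chi/K)$ for infinitely many $\chi$.
$$
\renewcommand\arraystretch{1.2}
\begin{array}{|l|l|l|l|}
\hline
n & A & K & \text{summand} \\
\hline\hline
\text{odd} & \text{arbitrary, of dimension $g$} & \text{containing $A[n]$, $\bmu_n$} & (\Z/n\Z)^{2g} \\
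\hline
3, 5 & \text{any elliptic curve} & \text{arbitrary} & (\Z/n\Z)^2 \\
\hline
3, 5 & \text{real multiplication, $n$ split} & \text{arbitrary} & \Z/n\Z \\
\hline
\end{array}
$$
The twists we construct are sparse, and we do not obtain the positive proportion
predicted in \cite{bklos}.

Our Selmer classes come from rational points on auxiliary groups that share torsion with $A$:
the multiplicative group in the first line of the table, and a pair of elliptic curves in the others.
This is the idea of visibility \cite{cremonamazur,agashestein}, and we compare local conditions
across quadratic twists as Mazur and Rubin do in \cite{mazurrubin}.  To see that the classes are
nonzero in $\Sh$ we compute their Cassels-Tate pairing.  In the first case it is an
Artin symbol in one of the quadratic fields of Nagell and Yamamoto \cite{yamamoto}.  In the second we
use the rational curve of Kuwata and Wang \cite{kuwatawang} on the Kummer surface of the two
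elliptic curves.  Along this curve the pairing is a finite sum of local terms, and we show that
the term at a suitable prime where the two elliptic curves have the same reduction is not constant.
In \S\ref{further} we discuss what remains open.

\subsection*{Notation}
We write $G_L$ for the absolute Galois group of a field $L$.  For each place $v$ of $K$ we fix
$\bar K \subset \bar K_v$, and write $I_v \subset G_v \subset G_K$ for the inertia and decomposition groups.
The dual of $A$ is $A^\vee$, and $e : A[n] \times A^\vee[n] \to \bmu_n$ is the Weil pairing.
Roots of unity are written additively when they are values of cochains or pairings.  All cochains are continuous.

If a group acts on $D$ and $\chi$ is a quadratic (possibly trivial) character of that group, $D^\chi$ is $D$ with the
action multiplied by $\chi$.  Thus $A^\chi(\bar K) = A(\bar K)^\chi$, and the Weil pairing of $A^\chi$ is again $e$.

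\section{The Cassels-Tate pairing}
\label{ct}

In this section $A$ is an abelian variety over a number field $K$, and $n$ is odd.

\begin{defn}
A cocycle $G_v \to A[n]$ is {\em soluble} if its class is in the image of the Kummer map
$A(K_v) \to H^1(K_v,A[n])$, or equivalently if it is a coboundary in $A(\bar K_v)$.
A cocycle on $G_K$ that is soluble at every place defines an element of $\Sh(A/K)[n]$.
\end{defn}

For congruent elliptic curves the next lemma is contained in the proof of \cite[Theorem 6.1]{mazurrubin}.

\begin{lem}
\label{good}
Suppose $v \nmid n\infty$, $A$ and $A'$ are abelian varieties with good reduction at $v$, and
$\iota : A'[n] \to A[n]$ is $G_v$-equivariant.  For every quadratic character $\chi$ of $G_v$,
the map $\iota$ takes soluble cocycles for $A'^\chi$ to soluble cocycles for $A^\chi$.
\end{lem}

\begin{proof}
If $\chi$ is unramified then both twists have good reduction, and the soluble classes are
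the unramified ones.  If $\chi$ is ramified then an element of $I_v$ acts as $-1$ on $A^\chi[n]$ and
on its Cartier dual.  So $H^0$ and $H^2$ of $A^\chi[n]$ vanish, and $H^1(K_v,A^\chi[n]) = 0$ by the
Euler characteristic formula.
\end{proof}

We use the following description of the Cassels-Tate pairing
$\langle\;,\;\rangle$ between $\Sh(A/K)$ and $\Sh(A^\vee/K)$, normalizing its sign accordingly.

\begin{prop}[{\cite[proof of Proposition I.6.9]{milne}, \cite[\S12.2]{poonenstoll}}]
\label{ctdef}
Suppose $\xi : G_K \to A[n]$ and $\xi' : G_K \to A^\vee[n]$ are cocycles that are soluble everywhere.
Let $\tilde\xi : G_K \to A[n^2]$ be a cochain with $n\tilde\xi = \xi$, and $\eta$ a $2$-cochain with values
in $\bar K^\times$ such that $d\eta = d\tilde\xi \cup \xi'$.  For each $v$ choose $R_v \in A(\bar K_v)$ with
$d(nR_v) = \xi$ on $G_v$.  Then
$$
\langle \xi,\xi' \rangle = \sum_v \inv_v\bigl((\tilde\xi - dR_v) \cup \xi' - \eta\bigr).
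$$
\end{prop}

Each term is independent of $R_v$, because soluble classes are orthogonal under the local Tate pairing.

\begin{defn}
\label{Bdef}
Let $\tilde M_1$ be a $G_K$-module, free of finite rank over $\Z/n^2\Z$, and $M_1 := n\tilde M_1$.
Let $M_2$ be a finite $G_K$-module killed by $n$, and let
$$
\iota_1 : M_1 \to A[n], \qquad \iota_2 : M_2 \to A^\vee[n]
$$
be $G_K$-equivariant.  Extend $\iota_1$ to a homomorphism of groups $\tilde\iota_1 : \tilde M_1 \to A[n^2]$.
For $g \in G_K$ the map $g\tilde\iota_1 g^{-1} - \tilde\iota_1$ vanishes on $M_1$, so there is a unique
$\epsilon(g) \in \Hom(M_1,A[n])$ with
$$
\epsilon(g)(nx) = g\tilde\iota_1(g^{-1}x) - \tilde\iota_1(x) \quad\text{for $x \in \tilde M_1$}.
$$
Put $N := M_1 \otimes M_2$, and define a cocycle $B : G_K \to \Hom(N,\bmu_n)$ by
$$
B(g)(x \otimes y) := e(\epsilon(g)x,\iota_2 y).
$$
Twisting $\tilde M_1$, $M_2$ and $A$ by the same quadratic character changes neither $N$ nor $B$.
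\end{defn}

For $n = 2$, a calculation like the next one is used in \cite[Theorem 3.2]{smithgov} and \cite{morgan}
to compare the pairings of two quadratic twists.

\begin{lem}
\label{formula}
Let $\chi$ be a quadratic character of $G_K$, let $\tilde\alpha : G_K \to \tilde M_1^\chi$ and
$\beta : G_K \to M_2^\chi$ be cocycles, and put $\alpha := n\tilde\alpha$.  Suppose that $w : G_K \to N$
satisfies $dw = -\alpha\cup\beta$, that is,
\begin{equation}
\label{w}
w(gh) = w(g) + gw(h) + \alpha(g) \otimes g\beta(h).
\end{equation}
If $\iota_1\alpha$ and $\iota_2\beta$ are soluble everywhere for $A^\chi$ and $(A^\vee)^\chi$, then
$\langle \iota_1\alpha,\iota_2\beta \rangle = \sum_v h_v$, where
\begin{equation}
\label{h}
h_v := \inv_v\bigl((\tilde\iota_1\tilde\alpha - dR_v) \cup \iota_2\beta - B \cup w\bigr)
\end{equation}
and $R_v \in A^\chi(\bar K_v)$ satisfies $d(nR_v) = \iota_1\alpha$ on $G_v$.
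\end{lem}

\begin{proof}
Since $\tilde\alpha$ is a cocycle,
$$
d(\tilde\iota_1\tilde\alpha)(g,h) = g\tilde\iota_1(\tilde\alpha(h)) - \tilde\iota_1(g\tilde\alpha(h))
   = \epsilon(g)(g\alpha(h)).
$$
Hence $d(\tilde\iota_1\tilde\alpha) \cup \iota_2\beta = B \cup \alpha \cup \beta = d(B \cup w)$.
Apply Proposition \ref{ctdef} with $\tilde\xi = \tilde\iota_1\tilde\alpha$ and $\eta = B \cup w$.
\end{proof}

To evaluate \eqref{h} at a finite place $v \nmid n$ we will use two standard facts.  First, a
$\bmu_n$-valued $2$-cocycle inflated from $G_v/I_v$ has invariant zero.  Second, if
$\nu : G_v \to \Z/n\Z$ is an unramified homomorphism and $\kappa_x \in H^1(K_v,\bmu_n)$ is the Kummer
class of $x \in K_v^\times$, then
\begin{equation}
\label{symbol}
\inv_v(\nu \cup \kappa_x) = \pm\,\nu(\Frob_v)\ord_v(x)/n,
\end{equation}
with a sign that depends only on conventions.

\section{Main theorem}

Fix a number field $K$ and an odd integer $n \ge 3$.

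\begin{thm}
\label{main}
Suppose $A$ is an abelian variety over $K$, and $M$ is a nonzero direct summand of the $G_K$-module
$A[n]$ that is free over $\Z/n\Z$.  Suppose that either
\begin{enumerate}
\item[(a)]
$\bmu_n \subset K$ and $G_K$ acts trivially on $M$, or
\item[(b)]
$n$ is $3$ or $5$, $M$ has rank $2$, and $\bigwedge^2 M \cong \bmu_n$.
\end{enumerate}
Then for infinitely many quadratic characters $\chi$ of $K$, the group $\Sh(A^\chi/K)$ has a
direct summand isomorphic to $\Z/n\Z$.  If \textup{(a)} holds, or if $A$ is an elliptic curve, then for
infinitely many $\chi$ it has a direct summand isomorphic to $M$.
\end{thm}

In \S\ref{proofs} we will prove that one can also prescribe $\chi$ at finitely many places.
No finiteness of $\Sh$ is assumed.  Here are some consequences.

\begin{cor}
Let $A/K$ be an abelian variety of dimension $g \ge 1$, and $L$ a number field containing $K(A[n],\bmu_n)$.
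Then $(\Z/n\Z)^{2g}$ is a direct summand of $\Sh(A^\chi/L)$ for infinitely many quadratic characters $\chi$ of $L$.
\end{cor}

\begin{proof}
Apply case (a) over $L$, with $M = A[n]$.
\end{proof}

\begin{cor}
\label{ell}
Let $E$ be an elliptic curve over $K$.
\begin{enumerate}
\item[(i)]
If $p$ is $3$ or $5$, then $(\Z/p\Z)^2$ is a direct summand of $\Sh(E^\chi/K)$ for infinitely many $\chi$.
\item[(ii)]
For every $r$ there is a multiquadratic extension $L/K$ such that $\Sh(E/L)$ contains $(\Z/15\Z)^r$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertion (i) is case (b) with $M = E[p]$.  If $L/K$ is multiquadratic, the odd part of $\Sh(E/L)$ is the
direct sum of the odd parts of $\Sh(E^\chi/K)$ over the characters $\chi$ of $\Gal(L/K)$.  So (ii) follows from (i).
\end{proof}

\section{Examples}

\begin{exa}
Suppose $\End_K(A)$ contains the ring of integers $\cO$ of a totally real field of degree $\dim A$.
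Let $p$ be $3$ or $5$, and suppose $\cO$ has a prime $\fp$ with $\cO_\fp = \Z_p$.  Then $A[\fp]$ is a
two-dimensional direct summand of $A[p]$, and its determinant is cyclotomic \cite[\S4.5]{ribet}.
So case (b) applies, and we get the last line of the table in the Introduction.  For abelian surfaces
with multiplication by the integers of $\Q(\sqrt{D})$, this gives elements of order $3$ if
$D \equiv 1 \pmod 3$ and elements of order $5$ if $D \equiv \pm 1 \pmod 5$.
\end{exa}

\begin{exa}
\label{fermat}
In case (a) the twists are explicit, and depend on $A$ only through its primes of bad reduction.
Take $n = 3$ and $K = \Q(\zeta)$, with $\zeta$ a primitive cube root of unity, and let $\chi$ be the character of
$$
K\bigl(\sqrt{729 - 32\zeta}\bigr)/K.
$$
If $A/K$ has good reduction outside $3$ and $A[3] \subset A(K)$, then $A[3]$ is a direct summand of
$\Sh(A^\chi/K)$.  This applies for instance to the curve $x^3+y^3 = 1$.  See Remark \ref{check} for the verification.
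\end{exa}

\section{The Cassels-Tate pairing, continued}
\label{family}

In this section $n = p$ is any odd prime, and $A$ is an abelian variety over $K$.  Fix elliptic curves
$$
E_i : y^2 = f_i(x) := x^3 + a_ix + b_i \qquad (i = 1, 2)
$$
over $K$ with $a_ib_i \ne 0$ and $j(E_1) \ne j(E_2)$, and $G_K$-equivariant maps
$\iota_1 : E_1[p] \to A[p]$ and $\iota_2 : E_2[p] \to A^\vee[p]$.  Let $\tilde\iota_1$, $N$ and $B$ be
as in Definition \ref{Bdef}, with $\tilde M_1 = E_1[p^2]$ and $M_2 = E_2[p]$.
We will apply Lemma \ref{formula} to a one-parameter family of twists.  (For a different use of the
pairing in an algebraic family, see \cite{ctpoonen}.)

\subsection{A family of twists}
Following Kuwata and Wang \cite{kuwatawang}, put
$$
X(s) := \frac{b_2 - b_1s^6}{s^2(a_1s^4 - a_2)}, \quad\text{so that}\quad f_2(s^2X(s)) = s^6f_1(X(s)).
$$
Since $j(E_1) \ne j(E_2)$, the numerator and denominator are coprime, so $f_1(X(s))$ has a triple pole
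at each root of $a_1s^4 - a_2$.  Let $C$ be the smooth, projective, geometrically connected curve
$y^2 = f_1(X(s))$.  It has morphisms
$$
P_1 := (X,y) : C \to E_1, \qquad P_2 := (s^2X,s^3y) : C \to E_2,
$$
and the involution $y \mapsto -y$ negates both.

Let $\Omega \supset \bar K$ be the maximal extension of $K(C)$ unramified over $C$.  It is Galois over $K(s)$.
Let $\Pi := \Gal(\Omega/K(s))$, which acts on $G_K$-modules through $\Pi \to G_K$, and let $\chi$ be
the quadratic character of $\Pi$ with kernel $\pi_1(C)$.  Multiplication by $p$ is \'etale, so we can
choose $Q_i \in E_i(\Omega)$ with $p^2Q_1 = P_1$ and $pQ_2 = P_2$.  Define cocycles on $\Pi$ by
$$
\tilde\alpha(g) := \chi(g)gQ_1 - Q_1 \in E_1[p^2]^\chi, \qquad \beta(g) := \chi(g)gQ_2 - Q_2 \in E_2[p]^\chi,
$$
and let $\alpha := p\tilde\alpha$.

\begin{lem}
\label{wexists}
There is a cochain $w : \Pi \to N$ satisfying \eqref{w}.
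\end{lem}

\begin{proof}
Since $p$ is odd, $H^2(\Pi,N)$ injects into $H^2(\pi_1(C),N)$, and hence into the \'etale cohomology group $H^2(C,N)$.
The image $\theta$ of $\alpha\cup\beta$ is the cup product of the Kummer classes of $P_1$ and $P_2$.
It is fixed by $y \mapsto -y$, so it lies in the subgroup $H^2(\PP^1_K,N)$.  The automorphism
$(s,y) \mapsto (-s,y)$ of $C$ fixes $P_1$ and negates $P_2$, so it negates $\theta$.  But $K$-automorphisms
of $\PP^1$ act trivially on
$$
H^2(\PP^1_K,N) = H^2(K,N) \oplus H^0(K,N(-1))\cdot c_1(\cO(1)).
$$
Therefore $\theta = 0$.
\end{proof}

Fix such a $w$.  Let $L$ be $K$ or one of its completions, and call $t \in \PP^1(L)$ {\em regular} if it is not
a branch point of $s : C \to \PP^1$.  A geometric point of $\Omega$ above a regular $t$, compatible with
$\bar K \subset \bar L$, gives a homomorphism $\sigma_t : G_L \to \Pi$ lifting $G_L \to G_K$.  Changing the
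point conjugates $\sigma_t$ by an element of $\ker(\Pi \to G_K)$.  We write $\chi_t$, $\tilde\alpha_t$, $\alpha_t$,
$\beta_t$, $w_t$ for the compositions with $\sigma_t$.  Then $\chi_t$ is the character of the fiber of $C$
over $t$, and $\tilde\alpha_t$ and $\beta_t$ are Kummer cocycles of the specializations
$P_1(t) \in E_1^{\chi_t}(L)$ and $P_2(t) \in E_2^{\chi_t}(L)$.

\subsection{The local terms}

\begin{defn}
A regular $t \in \PP^1(K_v)$ is {\em admissible} if $\iota_1\alpha_t$ and $\iota_2\beta_t$ are soluble for
$A^{\chi_t}$ and $(A^\vee)^{\chi_t}$.  In that case $h_v(t)$ denotes the invariant \eqref{h} formed with
$\tilde\alpha_t$, $\beta_t$ and $w_t$.
\end{defn}

\begin{lem}
\label{local}
\begin{enumerate}
\item[(i)]
The value $h_v(t)$ does not depend on the choice of $\sigma_t$.
\item[(ii)]
The admissible points form an open subset of $\PP^1(K_v)$, on which $\chi_t$ and $h_v(t)$ are locally constant.
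\item[(iii)]
For all but finitely many $v$, every regular $t \in \PP^1(K_v)$ is admissible and has $h_v(t) = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we write cochains in homogeneous form.  Let $H := \sigma_t(G_v) \cong G_v$.  For a discrete $H$-module $D$,
let $C^i_H(D)$ be the group of continuous $H$-equivariant maps $\Pi^{i+1} \to D$.  This is exact in $D$, and
restriction to $H^{i+1}$ respects cup products and induces isomorphisms on cohomology.  Since $t$ is
admissible, there is an $R \in C^0_H(A^{\chi_t}(\bar K_v))$ with $d(pR) = \iota_1\alpha$.  The expression in \eqref{h}
then defines a cocycle in $C^2_H(\bmu_p)$, with invariant $h_v(t)$.  Translation by $\gamma \in \ker(\Pi \to G_K)$,
which we let act on $A^{\chi_t}(\bar K_v)$ by $\chi(\gamma)$, carries $C^\bullet_H$ to $C^\bullet_{\gamma H\gamma^{-1}}$.
It fixes the $\Pi$-equivariant cochains $\tilde\iota_1\tilde\alpha$, $\iota_2\beta$ and $B \cup w$, and induces the
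identity on $H^2(G_v,\bmu_p)$.  So it takes our cocycle to one of the same shape for $\gamma\sigma_t\gamma^{-1}$,
with the same invariant.

Choose a finite Galois subextension $\Omega_0/K(s)$ of $\Omega$ such that $\chi$, $\tilde\alpha$, $\beta$, $w$, $B$ and
the actions on all our finite modules factor through $\Gal(\Omega_0/K(s))$.  By Krasner's lemma, if $t'$ is close to $t$ then
$\sigma_{t'}$ can be chosen to agree with $\sigma_t$ on $\Omega_0$.  All the cochains attached to $t$ and $t'$ are then equal.
This proves (ii).

The covering of $C$ given by $\Omega_0$ is finite \'etale, so for almost all $v$ it extends to a finite \'etale covering of
a proper model of $C$ over the integers of $K_v$.  Take such a $v \nmid p$ at which $A$, $E_1$ and $E_2$ have good reduction.
Every regular $t$ is admissible by Lemma \ref{good}.  Let $I' := I_v \cap \ker\chi_t$.  The points of $C$ above $t$
are rational over the fixed field of $\ker\chi_t$, so $\sigma_t(I')$ acts trivially on $\Omega_0$.  The point
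$p^2R_v$ of $A$ is rational over the same field, so $I'$ fixes $R_v$.  Hence the cocycle in \eqref{h} is inflated
from $G_v/I'$.  This group is an extension of $\hat\Z$ by a group of order at most $2$, so $H^2(G_v/I',\bmu_p) = 0$.
This proves (iii).
\end{proof}

By Lemma \ref{formula}, if $t \in \PP^1(K)$ is admissible at every place then
\begin{equation}
\label{sum}
\langle \iota_1\alpha_t, \iota_2\beta_t \rangle = \sum_v h_v(t).
\end{equation}

\subsection{A prime where the two curves have the same reduction}
At such a prime $C$ acquires an elliptic component, which maps to the diagonal of $E_1 \times E_2$.
Degenerations of this kind are a known source of elements of $K_1$ of a product of elliptic curves
\cite{mildenhall,flach,sreekantan}.  Here they make the local term vary.

\begin{prop}
\label{key}
Suppose $\fl \nmid 6p$ is a prime of $K$ where $A$ has good reduction, and
\begin{enumerate}
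\item[(i)]
$a_i$, $b_i$ and $4a_i^3+27b_i^2$ are units at $\fl$, with $a_1 \equiv a_2$ and $b_1 \equiv b_2 \pmod{\fl}$,
\item[(ii)]
$\ord_\fl(j(E_1) - j(E_2)) = 1$,
\item[(iii)]
$G_\fl$ acts trivially on $E_1[p]$.
\end{enumerate}
Let $\bar E$ be the common reduction, and identify $E_1[p] = \bar E[p] = E_2[p]$.  If the bilinear form
$B_0 := B(\Frob_\fl)$ on $\bar E[p]$ is not symmetric, then $h_\fl$ is not constant.
\end{prop}

\begin{proof}
Every regular point is admissible, by Lemma \ref{good}.  Write $I = I_\fl$, and fix a uniformizer $\pi$ of $K_\fl$.
By (iii), $G_\fl$ acts trivially on $N$ and on $\bmu_p$.  Since $E_1[p^2]$ and $A[p^2]$ are unramified,
$B$ restricts to the homomorphism $\nu B_0$ on $G_\fl$, where $\nu : G_\fl \to \Z/p\Z$ is unramified with $\nu(\Frob_\fl) = 1$.

\medskip\noindent{\em Step 1: $h_\fl(t)$ measures the ramification of $w_t$.}
Suppose $\chi_t$ is unramified.  Then $\tilde\alpha_t$, $\beta_t$ and $dR_\fl$ are inflated from $G_\fl/I$, and
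\eqref{w} gives $w_t(g\tau) = w_t(g) + w_t(\tau)$ for $g \in G_\fl$ and $\tau \in I$.  The homomorphism $w_t|_I$
factors through $\kappa_\pi$, so it extends to a homomorphism $\omega : G_\fl \to N$, and $w_t - \omega$
is inflated from $G_\fl/I$.  Therefore
$$
h_\fl(t) = -\inv_\fl(B \cup \omega) = -\inv_\fl(\nu \cup B_0\omega).
$$
By \eqref{symbol}, $h_\fl(t)$ determines
$$
\psi_t := B_0 \circ w_t|_I \in \Hom(I,\bmu_p).
$$
Let $t_0 := \infty$, and let $t_1 \in K_\fl$ be the sixth root of $b_2/b_1$ that is congruent to $1$.  Then
$X(t_0) = -b_1/a_1$ and $X(t_1) = 0$, and the values of $f_1$ at these points are the units $-b_1^3/a_1^3$ and $b_1$.
So $t_0$ and $t_1$ are regular and their characters are unramified.  We will show that $\psi_{t_0} \ne \psi_{t_1}$.

\medskip\noindent{\em Step 2: a model of $C$.}
Let $\cO$ be the ring of integers of the maximal unramified extension of $K_\fl$, and $\cE_i/\cO$ the Weierstrass
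model of $E_i$.  Write $\bar E : y^2 = f(x) = x^3+ax+b$.  The only points of $\PP^1_\cO$ where $X$ or $s^2X$ is
undefined are the points $s = \pm1$ of the special fiber.  If $\fm := (\pi,s-1)$, then modulo $\fm^2$
$$
b_2 - b_1s^6 \equiv (b_2-b_1) - 6b_1(s-1), \qquad a_1s^4 - a_2 \equiv (a_1-a_2) + 4a_1(s-1).
$$
The determinant of these two expressions is $\delta := 4a_1(b_2-b_1) - 6b_1(a_2-a_1)$.  Now $j(E_1)-j(E_2)$ is a unit times
$a_1^3b_2^2 - a_2^3b_1^2$, which is congruent to $a_1^2b_1\delta/2$ modulo $\pi^2$.  By (ii), $\ord_\fl(\delta) = 1$,
so $b_2-b_1s^6$ and $a_1s^4-a_2$ generate $\fm$ locally.

Let $\cP$ be obtained from $\PP^1_\cO$ by blowing up $\fm$ and deleting the point $s = -1$ of the special fiber.
It is regular, and its special fiber is the reduced union of the strict transform $Z_0$ and the exceptional line $Z_1$.
Both $X$ and $s^2X$ are morphisms $\cP \to \PP^1_\cO$, and $X$ maps $Z_1$ isomorphically onto the special fiber.  On $Z_0$,
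$$
X = -\frac{b\,(s^4+s^2+1)}{a\,s^2(s^2+1)}.
$$
At the node $Z_0 \cap Z_1$ this has the value $-3b/2a$, and
\begin{equation}
\label{node}
f(-3b/2a) = -b(4a^3+27b^2)/8a^3 \ne 0.
\end{equation}

Form the fiber product of $X : \cP \to \PP^1_\cO$ and $x : \cE_1 \to \PP^1_\cO$, and let $\cC$ be the open subscheme where
at least one of the two projections is \'etale.  Then $\cC$ is regular, its generic fiber is a dense open subset of
$C \otimes \cO[1/\pi]$, and its special fiber is the reduced union of the inverse images $D_0$, $D_1$ of $Z_0$, $Z_1$.
The curve $D_0$ is irreducible, because on $Z_0$ the function $f(X)$ has triple poles at $s^2 = -1$.
The map $X$ is \'etale at every point of $Z_1$ other than the node, and by \eqref{node} the map $x$ is \'etale above the
image of the node.  So $\cC$ contains the whole inverse image of $Z_1$, and $P_1 : \cC \to \cE_1$ maps $D_1$ isomorphically onto $\bar E$.
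Since $\cC$ is normal, $s^2X$ is a morphism, and $x : \cE_2 \to \PP^1_\cO$ is finite, $P_2$ also extends to a morphism
$\cC \to \cE_2$.  On $D_1$ we have $s = 1$, so $P_2 = P_1$ there.

Finally, $t_i$ lifts to a section $c_i \in \cC(\cO)$ that meets $D_i$.  As $\cC$ is regular, $c_i$ does not meet $D_{1-i}$.

\medskip\noindent{\em Step 3: a Heisenberg covering.}
Let $\cH$ be the set $\bar E[p] \times \bar E[p] \times \bmu_p$ with the group law
$$
(x,y,z)(x',y',z') = (x+x',\; y+y',\; z+z'+B_0(x\otimes y')).
$$
Its subgroup $\bmu_p$ is central.  The group $\Gamma := \pi_1(\cC[1/\pi])$ maps to $\pi_1(C) \subset \Pi$ and to $I$.  By \eqref{w},
$$
\rho := (\alpha,\beta,B_0\circ w) : \Gamma \to \cH
$$
is a homomorphism.  Its first two coordinates are unramified on $\cC$, because $P_1$ and $P_2$ extend to $\cC$.
So $\rho$ maps the inertia group $J_i$ at the generic point of $D_i$ into $\bmu_p$.  Since $\pi$ is a uniformizer along $D_i$,
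the map $\Hom(I,\bmu_p) \to \Hom(J_i,\bmu_p)$ is bijective.  Hence there is a $\psi_i \in \Hom(I,\bmu_p)$ such that the
homomorphism $\rho_i := \rho\cdot(0,0,-\psi_i)$ is trivial on $J_i$.  By the Zariski-Nagata purity theorem, $\rho_i$ is
unramified on $\cC - D_{1-i}$.  Its pullback by $c_i$ is therefore trivial, which says that $\psi_{t_i} = \psi_i$.

Suppose that $\psi_{t_0} = \psi_{t_1}$.  Then $\rho_0 = \rho_1$, and by purity again this homomorphism is unramified
on all of $\cC$.  Restrict it to $\pi_1(D_1)$, which is abelian because $D_1$ is an elliptic curve over an algebraically
closed field.  Since $P_1 = P_2$ on $D_1$, the first two coordinates are both the canonical surjection onto $\bar E[p]$.
So for all $x, y \in \bar E[p]$ the image contains commuting elements $(x,x,*)$ and $(y,y,*)$.  This means that
$B_0(x \otimes y) = B_0(y \otimes x)$, contrary to our hypothesis.
\end{proof}

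\section{Proof of Theorem \ref{main}}
\label{proofs}

We will deduce Theorem \ref{main} from the following version with local conditions.

\begin{thm}
\label{main2}
Let $A$, $n$ and $M$ be as in Theorem \ref{main}.  Let $\Sigma$ be a finite set of places of $K$, and for $v \in \Sigma$
let $\chi_v$ be a quadratic character of $G_v$.  There is a quadratic character $\chi$ of $K$, restricting to $\chi_v$
for every $v \in \Sigma$, such that $\Sh(A^\chi/K)$ has a direct summand isomorphic to $\Z/n\Z$, and one
isomorphic to $M$ if \textup{(a)} holds or $A$ is an elliptic curve.
\end{thm}

Direct summands will arise as follows.  Suppose $U$ and $V$ are finite abelian groups, with homomorphisms to the
Shafarevich-Tate groups of an abelian variety and of its dual, and suppose the Cassels-Tate pairing pulls back to a perfect
pairing on $U \times V$.  Then $\Sh \to \Hom(V,\Q/\Z) \cong U$ is a retraction, so $U$ is a direct summand of $\Sh$.

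\begin{proof}[Proof of Theorem \ref{main2} in case \textup{(a)}]
Here $K$ has no real places.  We may assume that $\Sigma$ consists of finite places, and that some $\chi_v$ is nontrivial.
Fix an isomorphism $\log : \bmu_n \to \Z/n\Z$, and an element $c \in K^\times$ with $[K(c^{1/n}):K] = n$.  Let $S$ be a finite set
of primes containing $\Sigma$, the primes dividing $n$, the primes where $c$ is not a unit, and the bad primes of $A$.
Choose a prime $\fp \notin S$ whose Frobenius generates $\Gal(K(c^{1/n})/K)$.  Then
$m := \log\kappa_c(\Frob_\fp)$ is a unit in $\Z/n\Z$.

By the Chinese remainder theorem there is an $x \in K^\times$ such that $1/x \in \fp^{-1}$, $\ord_\fp(x) = 1$,
$|x|_v$ is as large as we please for $v \in S$, and $K_v(\sqrt{-cx})$ corresponds to $\chi_v$ for $v \in \Sigma$.
Let $r$, $r'$ be the roots of $T^2 - T + cx^n$, and put
$$
F := K(r) = K\bigl(\sqrt{1-4cx^n}\bigr), \qquad z := r/r'.
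$$
Since $n$ is odd and $|x|_v$ is large, the character $\chi$ of $F/K$ restricts to $\chi_v$ for $v \in \Sigma$.
The element $z$ has norm $1$, and its local behavior is as follows.
\begin{itemize}
\item
At primes above $S$, $z = r/(1-r)$ is close to $-1$, so it is an $n$-th power.
\item
At primes not above $S$ or $\fp$ we have $\ord(cx^n) \le 0$, so $r$ and $r'$ have the same valuation and $z$ is a unit.
\item
The prime $\fp$ splits as $\fP\fP'$, with $r' \equiv 1 \pmod{\fP}$.  Since $z = cx^n/r'^2$, we have $\ord_\fP(z) = n$
and $z \in c\,(F_\fP^\times)^n$.  By conjugation, $\ord_{\fP'}(z) = -n$ and $z \in c^{-1}(F_{\fP'}^\times)^n$.
\end{itemize}

Let $\tilde\alpha : G_F \to \bmu_{n^2}$ be a Kummer cocycle of $z$, and put $\alpha := n\tilde\alpha$ and $\beta := \log\alpha$.
Then $\alpha$ and $\beta$ are homomorphisms, unramified everywhere and trivial on the decomposition groups above $S$.
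The cochain $w(g) := \frac12\alpha(g)\otimes\beta(g)$ satisfies \eqref{w}.

Let $V \subset A^\vee[n]$ be the annihilator of a $G_K$-stable complement of $M$.  Then $e$ is perfect on $M \times V$,
and $G_K$ acts trivially on $V$.  For $u \in M$ and $u' \in V$, the cocycles $\beta u$ and $\beta u'$ are soluble at every
place of $F$, since they are trivial above $S$ and unramified elsewhere.  We compute their pairing by Lemma \ref{formula}
over $F$, with trivial twist and
$$
\tilde M_1 = \bmu_{n^2}, \quad M_2 = \Z/n\Z, \quad \iota_1(\zeta) = \log(\zeta)u, \quad \iota_2(k) = ku'.
$$
At a prime above $S$ both $\beta$ and $w$ vanish, so the local term is zero.  At any other prime $v$ of $F$, write
$\ord_v(z) = nk$ and let $\pi$ be a uniformizer.  On $G_v$ the cochains $\tilde\alpha - k\kappa_\pi$, $dR_v$, $\beta$, $B$ and $w$
are all inflated from $G_v/I_v$.  Hence by \eqref{symbol}
$$
h_v = k\inv_v(\iota_1\kappa_\pi \cup \iota_2\beta) = \pm\, k\,\beta(\Frob_v)\log e(u,u')/n.
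$$
The pair $(k,\beta(\Frob_v))$ is $(1,m)$ at $\fP$ and $(-1,-m)$ at $\fP'$, and $k = 0$ at the remaining primes.  Thus
$$
\langle \beta u, \beta u' \rangle = \pm\, 2m\log e(u,u')/n,
$$
which is a perfect pairing on $M \times V$.  So $u \mapsto \beta u$ embeds $M$ as a direct summand of $\Sh(A/F)$.
Since $z$ has norm $1$, the nontrivial element of $\Gal(F/K)$ acts on this summand as $-1$.  The $-1$ eigenspace of the
odd part of $\Sh(A/F)$ is the odd part of $\Sh(A^\chi/K)$, and the result follows.
\end{proof}

\begin{rem}
\label{check}
The number $2m$ is the value of the unramified character $\beta$ on the ideal whose $n$-th power is $(z)$.
Pairings of this kind on class groups are studied in \cite{lst}.

For Example \ref{fermat}, take $S = \{(\sqrt{-3})\}$, $c = \zeta$, $\fp = (2)$ and $x = 2/9$.  The prime $\fp$ is inert in
$K(\bmu_9)$.  Above $3$ we have $-z \equiv 1 \pmod{27}$, so $z$ is a cube.  Finally
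$1-4cx^3 = (729-32\zeta)/27^2$ is not a square, because the norm $555793$ of its numerator is not a square.
\end{rem}

For case (b) we need a supply of elliptic curves with prescribed $p$-torsion.  The following lemma is known
(see \cite{rubinsilverberg,sbtaylor}), and we include its short proof.

\begin{lem}
\label{rational}
Let $p$ be $3$ or $5$, and $M$ a two-dimensional $\F_p[G_K]$-module with a fixed isomorphism $\bigwedge^2 M \cong \bmu_p$.
Let $Y/K$ be the moduli space of pairs $(E,\phi)$, where $E$ is an elliptic curve and $\phi : E[p] \to M$ is an isomorphism
taking the Weil pairing to $\wedge$.  Then $Y$ is a dense open subset of $\PP^1_K$.
\end{lem}

\begin{proof}
The curve $Y$ is a twist of $Y(p)$.  It is a fine moduli space, and its smooth completion has genus $0$.  The universal curve has
reduction of type $\mathrm{I}_p$ at each of the $4$ (if $p = 3$) or $12$ (if $p = 5$) cusps.  Its discriminant thus has degree
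$12$ or $60$, so the invariant differentials of its N\'eron model form a line bundle over $K$ of degree $1$ or $5$.
A conic with a line bundle of odd degree is isomorphic to $\PP^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} in case \textup{(b)}]
Write $p = n$, and let $Y$ be as in Lemma \ref{rational}.  Let $\iota : M \to A[p]$ be the inclusion.  Dualizing a
$G_K$-equivariant projection $A[p] \to M$ gives an equivariant map $\iota' : M \to A^\vee[p]$ with
$e(\iota x,\iota' y) = x \wedge y$.  We will choose points $(E_1,\phi_1)$ and $(E_2,\phi_2)$ of $Y(K)$ and apply
\S\ref{family} with $\iota_1 := \iota\phi_1$ and $\iota_2 := \iota'\phi_2$.

\medskip\noindent{\em Step 1: the curve $E_1$ and the prime $\fl$.}
Let $L := K(A[p^2])$.  The curve $X(p^2)$ has genus at least $2$, so by Faltings' theorem the elliptic curves over $L$ with
rational $p^2$-torsion have only finitely many $j$-invariants.  Hence we can choose $(E_1,\phi_1) \in Y(K)$ with
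$j(E_1) \ne 0, 1728$ and $L(E_1[p^2]) \ne L$.  Fix an equation $y^2 = x^3+a_1x+b_1$ for $E_1$.  Let $S_0$ be a finite set of places
containing $\Sigma$, the places dividing $6p\infty$, the bad primes of $A$, and the primes where one of
$a_1$, $b_1$, $4a_1^3+27b_1^2$ is not a unit.

By the Chebotarev theorem there is a prime $\fl \notin S_0$ that splits completely in $L$ but not in $L(E_1[p^2])$.
Then $G_\fl$ acts trivially on $E_1[p] \cong M$, and there is a nonzero $T \in \End(E_1[p])$ with
$$
\Frob_\fl^{-1}x - x = T(px) \quad\text{for $x \in E_1[p^2]$}.
$$
Since $\Frob_\fl$ is trivial on $A[p^2]$, Definition \ref{Bdef} gives $\epsilon(\Frob_\fl) = \iota_1T$.
The group $\SL(E_1[p])$ spans $\End(E_1[p])$, so it contains an element $\gamma$ with $\tr(\gamma^{-1}T) \ne 0$.

\medskip\noindent{\em Step 2: the curve $E_2$.}
Let $\pi$ be a uniformizer of $K_\fl$, and let $E'/K_\fl$ be the curve $y^2 = x^3+a_1x+b_1+\pi$.  It has the same
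reduction $\bar E$ as $E_1$, and $\ord_\fl(j(E_1)-j(E')) = 1$.  Identifying $E'[p] = \bar E[p] = E_1[p]$, we get a
point $(E',\phi_1\gamma) \in Y(K_\fl)$.  By Lemma \ref{rational} and weak approximation, there is a point
$(E_2,\phi_2) \in Y(K)$ close to $(E',\phi_1\gamma)$ at $\fl$ and close to $(E_1,\phi_1)$ at every $v \in S_0$.
Over each of these completions $E_2$ has an equation close to the given one, with corresponding $p$-torsion points close to each other.
These equations are rescalings of a single equation over $K$.  Approximating the scaling factors by an element of $K^\times$,
we obtain an equation $y^2 = x^3+a_2x+b_2$ for $E_2$ over $K$ such that
\begin{itemize}
\item
hypotheses (i)--(iii) of Proposition \ref{key} hold, and $\phi_2 = \phi_1\gamma$ on $\bar E[p]$,
\item
$a_2/a_1$ is a fourth power in $K_v$ for every $v \in S_0$.
\end{itemize}
If $\bar e$ is the Weil pairing on $\bar E[p]$, then
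$B_0(x\otimes y) = \bar e(Tx,\gamma y) = \bar e(\gamma^{-1}Tx,y)$, and so
$$
B_0(x\otimes y) - B_0(y\otimes x) = \tr(\gamma^{-1}T)\,\bar e(x,y).
$$
This is not identically zero.  By Proposition \ref{key}, $h_\fl$ is not constant.

\medskip\noindent{\em Step 3: admissible points.}
Suppose $v \in S_0$, and let $t \in K_v$ tend to a fourth root of $a_2/a_1$.  Then $X(t)$ and $t^2X(t)$ tend to infinity, so
the points $P_i(t)$ approach the origin in the finitely many twists $E_i^{\chi_t}(K_v)$.  Eventually they are divisible
by $p$, so $\alpha_t$ and $\beta_t$ are coboundaries and $t$ is admissible.  Moreover $f_1(X(t))$ takes values in every
square class, because it has a pole of odd order.  So there is an admissible $t_v \in K_v$, with $\chi_{t_v} = \chi_v$ if $v \in \Sigma$.

Suppose $v \notin S_0$, and let $t_v := \infty$.  This point is regular because $f_1(X(\infty)) = -b_1^3/a_1^3 \ne 0$.
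We have $P_2(\infty) = 0$, so $\beta_\infty$ is a coboundary.  Both $E_1$ and $A$ have good reduction at $v$, so
$\iota_1\alpha_\infty$ is soluble by Lemma \ref{good}.  Thus $t_v$ is admissible.

\medskip\noindent{\em Step 4: conclusion.}
Let $S$ be a finite set containing $S_0$, $\fl$, and the exceptional places of Lemma \ref{local}(iii).  By weak approximation and
Lemma \ref{local}(ii), there are regular points $t, t' \in K$, admissible everywhere, such that $\chi_t$ and $\chi_{t'}$
restrict to $\chi_v$ for $v \in \Sigma$, and
$$
h_v(t) = h_v(t_v) = h_v(t') \quad\text{for $v \in S - \{\fl\}$}, \qquad h_\fl(t) \ne h_\fl(t').
$$
By \eqref{sum} the pairings $\langle\iota_1\alpha_t,\iota_2\beta_t\rangle$ and $\langle\iota_1\alpha_{t'},\iota_2\beta_{t'}\rangle$
are different, so we may assume the first is nonzero.  Then $\iota_1\alpha_t$ generates a direct summand of
$\Sh(A^{\chi_t}/K)$ of order $p$.  If $A$ is an elliptic curve then $A = A^\vee$ and the pairing is alternating.  It is therefore
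perfect on the span of $\iota_1\alpha_t$ and $\iota_2\beta_t$, which is a direct summand isomorphic to $(\Z/p\Z)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given finitely many quadratic characters of $K$, choose a prime $v$ where all of them are unramified.  Theorem \ref{main2},
with $\Sigma = \{v\}$ and $\chi_v$ ramified, gives a character with the required property that is not among them.
\end{proof}

\section{Further questions and remarks}
\label{further}

\subsection{Larger primes}
The results of \S\ref{family} hold for every odd prime $p$.  We used $p \le 5$ only to find rational points on
the curve $Y$, which has genus at least $3$ when $p \ge 7$.  For a given $A/K$ and a larger $p$, the argument applies to any
pair $E_1$, $E_2$ that satisfies the hypotheses of Proposition \ref{key} at one prime and has admissible points at every place.
We do not know a source of such pairs in general.

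\begin{ques}
Does every elliptic curve over a number field have a quadratic twist whose Shafarevich-Tate group has an element of order $7$?
\end{ques}

\subsection{Larger subgroups}
The summands in Theorem \ref{main} have rank at most $2\dim A$.  In case (a), a larger summand would come from several independent
elements $z$ in one quadratic extension $F/K$, with an invertible matrix of Artin symbols.  Obtaining unbounded rank in this way
would require quadratic extensions of $K$ whose class groups have unbounded $n$-rank.

\begin{ques}
Is there an abelian variety $A/K$ and an odd prime $p$ for which $\dim_{\F_p}\Sh(A^\chi/K)[p]$ can be shown to be unbounded
as $\chi$ varies?
\end{ques}

\end{document}
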